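\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maintechnical}{Main Technical Theorem}
\newtheorem*{subspace}{Subspace Theorem}
\newtheorem*{realbounds}{Real Bounds}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{sublemma}{Sublemma}[lemma]
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Stochasticity of unimodal maps with algebraic growth number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an S-unimodal map whose topological entropy is the logarithm of an algebraic number $s>1$ has an absolutely continuous invariant probability measure, whatever the order of its critical point, unless the turning point of the tent map of slope $s$ is periodic. The exception is necessary and only concerns algebraic units. For example, the logistic map of entropy $\log(3/2)$ has such a measure.
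\end{abstract}
\maketitle

\section{Statement of results}

This paper is about how far a single number, the \emph{topological entropy}, determines the \emph{statistical} behaviour of an interval map. We work in the class $\mathcal U$ of unimodal maps with negative Schwarzian derivative and a non-flat critical point $c$ of arbitrary order $\ell>1$; the full definition is in section \ref{defs}. We find all the algebraic values of $e^{h_{top}}$ which force a map in $\mathcal U$ to have an absolutely continuous invariant measure. The proof has two parts. Failure of expansion along the critical orbit makes the kneading sequence very repetitive, and Diophantine approximation shows that an algebraic number cannot have such a kneading sequence.

\subsection{Stochastic maps and growth numbers}

\begin{definition}
A map $f\in\mathcal U$ is \emph{stochastic} if it has an invariant probability measure which is absolutely continuous with respect to Lebesgue measure. Its \emph{growth number} is $s(f)=e^{h_{top}(f)}\in[1,2]$.
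\end{definition}

For $s\in(1,2]$, the model for the maps of growth number $s$ is the tent map
\[
T_s(x)=1-s|x|,\qquad |x|\le 1/(s-1).
\]
If $0$ is periodic for $T_s$, there is a quadratic map of growth number $s$ with a periodic critical point, and this map is not stochastic. Otherwise all maps in $\mathcal U$ of growth number $s$ are topologically conjugate to $T_s$ (Lemma \ref{conj}).

\subsection{Stochastic values of the entropy}

Stochastic maps are abundant \cite{Jak81}, but it is hard to recognize a given map as stochastic. We consider the following form of this problem.

\begin{quote}
\emph{Given a specific number $s$, such as $3/2$, is every map $f\in\mathcal U$ of entropy $\log s$ stochastic?}
\end{quote}

It is not enough that $0$ be non-periodic. Johnson \cite{Joh87} found non-renormalizable quadratic maps with no periodic attractor which are not stochastic. The answer may also differ between conjugate maps \cite{Bru98}. For instance, all Fibonacci maps have the same entropy, yet the quadratic one is stochastic \cite{LM93} and those of large critical order are not \cite{BKNS96}. We answer the question for all algebraic numbers.

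\begin{theorem}\label{first}
Let $s\in(1,2]$ be algebraic. Every $f\in\mathcal U$ with $s(f)=s$ is stochastic if and only if $0$ is not periodic for $T_s$.
\end{theorem}

The point $T_s^n(0)$ is a polynomial in $s$ with all coefficients $\pm1$. So $0$ can be periodic only if $s$ is an algebraic unit. In particular the answer is positive for every rational $s\in(1,2]$.

\subsection{Earlier work}

The answer is positive if $0$ is not recurrent for $T_s$, by Misiurewicz's theorem \cite{Mis81}. This covers the algebraic numbers for which $0$ is strictly preperiodic. Bruin \cite{Bru94} gave topological conditions which imply stochasticity and allow recurrence. Sands \cite{San95} proved that for Lebesgue almost every $s$ all maps of growth number $s$ satisfy the Collet--Eckmann condition, and so are stochastic. That condition is a topological invariant of unimodal maps \cite{NP98}. For $\ell\le2$ there are criteria in terms of central returns \cite{MN00} and, for Sturmian combinatorics, in terms of a rotation number \cite{OV26}.

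To apply any of these results to a given $s$, one needs information on the orbit of $0$. For $s=3/2$ this orbit is infinite, and we do not know whether it is recurrent. To our knowledge the question was open for every non-integer rational $s$, even within the quadratic family. Indeed we know of no algebraic $s$ with an infinite turning orbit for which it had been answered.

\subsection{The Main Theorem}

A map $f\in\mathcal U$ has \emph{large derivatives} if
\begin{equation}\tag{LD}
\lim_{n\to\infty}|Df^n(f(c))|=\infty .
\end{equation}

\begin{maintheorem}
Let $f\in\mathcal U$ have algebraic growth number $s>1$, and suppose that $0$ is not periodic for $T_s$. Then $f$ satisfies LD.
\end{maintheorem}

A map in $\mathcal U$ which satisfies LD and has only repelling periodic points is stochastic \cite{BSS03}, with invariant density in $L^p$ for all $p<\ell/(\ell-1)$ \cite{BRSS08}. If it is topologically exact on its core $[f^2(c),f(c)]$, its correlations decay faster than any polynomial \cite[Theorem I]{RS14}. The map $T_s$ is exact on its core for $s>\sqrt2$. Together with Lemma \ref{conj} this gives Theorem \ref{first} and the following statements.

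\begin{corollary}
Under the hypotheses of the Main Theorem, $f$ has an invariant density which is in $L^p$ for every $p<\ell/(\ell-1)$. If $s>\sqrt2$, the corresponding measure is super-polynomially mixing.
\end{corollary}

\begin{corollary}
If $f\in\mathcal U$ is conjugate to a tent map $T_s$ and is not stochastic, then $s$ is transcendental. This applies to every non-renormalizable map with a wild Cantor attractor.
\end{corollary}

We do not obtain a rate in LD. In particular we do not decide whether these maps satisfy the Collet--Eckmann condition.

\subsection{Compressible kneading sequences}

The link between arithmetic and dynamics is a pair of conditions on $s$. Suppose that $0$ is not periodic for $T_s$, and put
\[
x_n=T_s^n(0),\qquad \varepsilon_n=-\operatorname{sign}x_n\quad(n\ge1).
\]
The sequence $(\varepsilon_n)$ is the \emph{kneading sequence}. We say that $s$ has \emph{at most exponential recurrence} if there is $A\ge1$ such that
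\begin{equation}\tag{ER}
|x_n|\ge s^{-An}\quad\text{for all }n\ge1 .
\end{equation}

\begin{definition}
Let $K\ge2$. The kneading sequence is \emph{$K$-compressible} if there is $B$ such that, for infinitely many $N$, we can write
\begin{equation}\label{parse}
\varepsilon_1\cdots\varepsilon_N=W_1W_2\cdots W_b,\qquad b\le B,
\end{equation}
where the lengths of the \emph{distinct} words among $W_1,\dots,W_b$ add up to at most $N/K$. We say that $s$ satisfies condition NC if, for some $K$, the kneading sequence is not $K$-compressible.
\end{definition}

Both conditions depend only on the topological class. It is essential that $K$ is fixed in NC while $B$ is arbitrary.

\begin{maintechnical}
Let $s\in(1,2]$.
\begin{enumerate}
\item[(a)] If $s$ is algebraic and the orbit of $0$ under $T_s$ is infinite, then $s$ satisfies ER and NC.
\item[(b)] If $s$ satisfies ER and NC, then every $f\in\mathcal U$ with $s(f)=s$ satisfies LD.
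\end{enumerate}
\end{maintechnical}

\subsection{Overview of the paper}

Section \ref{comb} describes the tent model and the principal nest. Part (a) is proved in section \ref{arith}. The Subspace Theorem was applied to repetitions in algebraic bases by Adamczewski and Bugeaud \cite{AB07}; see \cite{Ngu26} for recent developments. Their criterion needs one repetition which is long compared with the height of the base, and we have only many moderate ones. To use all of them at once we multiply a small linear form by a large family of monomials, a device of Corvaja and Zannier \cite{CZ02}.

Part (b) is proved in sections \ref{geometry} and \ref{derivative}. The principle that expansion follows from a bound on how much the critical itinerary copies itself is due to Sands \cite{San95} and, for several critical points, to Luzzatto and Wang \cite{LW06}. They control the proportion of time spent in long copies and obtain exponential growth. We have no control of that proportion, and work instead on windows of time $[N/K,N]$. We show that ER and NC force the scaling factors of the principal nest to tend to zero, by estimates on children of nice intervals of the kind used in \cite{LS12}. Small scaling factors are known to imply stochasticity \cite{BSS03}, and we include a direct proof that they imply LD.

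For $\ell\le2$, the decay of geometry theorem \cite{Lyu94,She06} could replace NC. For large $\ell$ that theorem fails, and this is why the Subspace Theorem is needed.

\subsection{S-unimodal maps with a non-flat critical point}\label{defs}

The class $\mathcal U$ consists of the $C^1$ maps $f$ of $I=[-1,1]$ into itself with the following properties.
\begin{itemize}
\item $f(\pm1)=-1$ and $Df(-1)>1$.
\item $Df$ vanishes at exactly one point $c$, an interior maximum.
\item Away from $c$, the map is $C^3$ with negative Schwarzian derivative.
\item Near $c$ we have $|\psi\circ f|=|\phi|^{\ell}$, where $\ell>1$ and $\phi,\psi$ are $C^3$ diffeomorphisms with $\phi(c)=\psi(f(c))=0$.
\end{itemize}
Thus $|Df(x)|$ is comparable to $|x-c|^{\ell-1}$ on $I$. We write $c_n=f^n(c)$. The letter $C$ denotes constants whose value may change from line to line.

We use three standard theorems, all in \cite{MS93}. First, $f$ has no wandering intervals. Second, every periodic orbit which is not hyperbolic repelling has $c$ in its immediate basin (Singer). Third, if all periodic orbits are hyperbolic repelling, then $|Df^n|$ grows exponentially, with uniform constants, along orbit segments which avoid a given neighbourhood of $c$ (Ma\~n\'e).

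\section{Combinatorial structure}\label{comb}

Fix $s\in(1,2]$ such that $0$ is not periodic for $T=T_s$, and let $f\in\mathcal U$ have growth number $s$.

\subsection{The tent model}

\begin{lemma}\label{conj}
All periodic orbits of $f$ are hyperbolic repelling, and there is an increasing homeomorphism $\pi$ with $\pi\circ f=T\circ\pi$.
\end{lemma}

\begin{proof}
By \cite{MT88} there is a continuous non-decreasing surjection $\pi$ with $\pi\circ f=T\circ\pi$ and $\pi(c)=0$. Suppose that some periodic orbit is not hyperbolic repelling. The component $Q\ni c$ of its immediate basin satisfies $f^p(Q)\subset Q$ for some $p\ge1$. The $T$-orbit of each point of $\pi(Q)$ converges to a cycle. Since $T$ is expanding, it is eventually periodic. There are only countably many such points, so the interval $\pi(Q)$ is $\{0\}$. Then $T^p(0)=0$, a contradiction.

So $f$ has neither periodic attractors nor wandering intervals. Hence every non-degenerate interval has infinitely many iterates containing $c$. If a fibre of $\pi$ were non-degenerate, this would again make $0$ periodic.
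\end{proof}

In particular $\varepsilon_n$ records the side of $c$ on which $c_n$ lies. Put $t=1/s$, $\theta_0=1$ and $\theta_n=\varepsilon_1\cdots\varepsilon_n$. Since $x_1=1$ and $x_{n+1}=1+s\varepsilon_nx_n$, induction gives
\begin{equation}\label{determinant}
D_n:=\sum_{j=0}^{n-1}\theta_jt^j=\theta_{n-1}t^{n-1}x_n .
\end{equation}
As $|x_n|\le1$, we have $|D_n|\le t^{n-1}$.

\subsection{Nice intervals}

An open interval $U\ni c$ is \emph{symmetric} if its endpoints have the same image. It is \emph{nice} if, in addition, $f^n(\partial U)\cap U=\emptyset$ for all $n\ge1$. There are arbitrarily small nice intervals \cite{Mar94}.

A \emph{pull-back} of $U$ of order $n\ge0$ is a component of $f^{-n}(U)$. If $U$ is nice and $V,V'$ are pull-backs of orders $n\le n'$, then $f^{n'}(\partial V)\cap U=\emptyset$. Therefore
\begin{equation}\label{nested}
V\cap V'\ne\emptyset\quad\Longrightarrow\quad V'\subset V .
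\end{equation}
In particular a pull-back of $U$ is either contained in $U$ or disjoint from it. We use three kinds of pull-backs.

If the orbit of $y$ meets $U$, the \emph{entry domain} $L_y(U)$ is the pull-back containing $y$ of least order $n\ge0$. By \eqref{nested}, $f^n$ maps it diffeomorphically onto $U$.

If $y\in U$ returns to $U$, its \emph{return domain} is the pull-back containing $y$ of least positive order. The return domain containing $c$ is called \emph{central}, and is again nice. The others are mapped diffeomorphically onto $U$ by the first return map.

A \emph{child} of $U$ of order $j\ge1$ is a pull-back $V\ni c$ of order $j$ such that $f^{j-1}$ maps a neighbourhood of $f(V)$ diffeomorphically onto $U$. Children are symmetric, and the central domain is a child.

\subsection{The principal nest}

Suppose that $c$ is recurrent, and let $I_0$ be a small nice interval. Let $r_m$ be the first return time of $c$ to $I_m$, and let $I_{m+1}$ be the central domain of $I_m$. By \eqref{nested},
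\begin{equation}\label{central}
\text{a pull-back of $I_m$ of positive order which meets $I_{m+1}$ lies in $I_{m+1}$.}
\end{equation}
The \emph{scaling factors} are $\sigma_m=|I_{m+1}|/|I_m|$.

For a symmetric interval $V$, define its \emph{depth} $\delta(V)$ by
\[
\pi(V)=(-s^{-\delta(V)},s^{-\delta(V)}),
\]
and put $\delta_m=\delta(I_m)$. We take $I_0$ so small that $\delta_0\ge\log_s2$, that $r_0\ge2\log_s2$, and that $c$ lies in the middle third of every symmetric interval contained in $I_0$.

If $V$ is a child of $I_m$ of order $j$, then $T^j$ is affine with slope $\pm s^j$ on each half of $\pi(V)$. Hence $s^{j-\delta(V)}\le2s^{-\delta_m}$, and so
\begin{equation}\label{depth}
\delta(V)\ge\max\{j,\ \delta_m+j/2\}.
\end{equation}
In particular the intervals $I_m$ shrink to $c$, and $r_m\to\infty$.

\subsection{Hyperbolic length}

For $U=(a,b)$ let $\rho_U(x)=(x-a)^{-1}+(b-x)^{-1}$. If $J\subset U$ is an interval and $G,G'$ are the components of $U\setminus J$, put
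\[
\lambda(J,U)=\int_J\rho_U
=\log\Big(1+\frac{|J|}{|G|}\Big)+\log\Big(1+\frac{|J|}{|G'|}\Big)
=\log\Big(1+\frac{|J||U|}{|G||G'|}\Big).
\]
This increases with $J$, decreases with $U$, and is at least $4|J|/|U|$. Write $\lambda_m=\lambda(I_{m+1},I_m)$. Since $c$ is in the middle third of $I_m$,
\begin{equation}\label{compare}
\lambda_m\ge4\sigma_m,\qquad\text{and}\qquad \lambda_m\le C\sigma_m\ \text{ if }\sigma_m\le1/12 .
\end{equation}
If $J\subset V\subset U$ and $\lambda(V,U)\le R$, then
\begin{equation}\label{contract}
\lambda(J,U)\le\tanh(R/4)\,\lambda(J,V).
\end{equation}
Indeed, after a M\"obius change of coordinates $U=(-1,1)$ and $V=(-u,u)$ with $u\le\tanh(R/4)$, and then $\rho_U\le u\rho_V$.

Finally, let $g:V\to U$ be a diffeomorphic branch of an iterate of $f$. Negative Schwarzian derivative gives $\rho_U(g(x))|Dg(x)|\ge\rho_V(x)$, see \cite[Chapter IV]{MS93}. So, for either endpoint $a$ of $V$,
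\begin{equation}\label{schwarz}
\lambda(J,V)\le\lambda(g(J),U),\qquad
|Dg(x)|\ge\frac{\dist(g(x),\partial U)}{2|x-a|}.
\end{equation}

\section{Algebraic growth implies ER + NC}\label{arith}

In this section $s$ is algebraic of degree $d$, and the orbit $(x_n)$ is infinite. Let $\Bbbk=\mathbb Q(s)$. We normalize the absolute values $|\cdot|_v$ of $\Bbbk$ so that the product formula holds and so that the place $v_0$ given by $\Bbbk\subset\mathbb R$ carries the usual absolute value. For $z=(z_1,\dots,z_n)\in\Bbbk^n$ let
\[
H(z)=\prod_v\max\{1,|z_1|_v,\dots,|z_n|_v\}.
\]
Then $H(t)=H(s)\ge s$. The product formula gives Liouville's inequality $|y|\ge1/H(y)$ for non-zero $y\in\Bbbk$. If $P$ is a polynomial of degree at most $L$ with at most $L$ non-zero coefficients, all $\pm1$, then
\begin{equation}\label{height}
H(P(s)),\ H(P(t))\le L^dH(s)^L .
\end{equation}
In particular $|x_n|\ge n^{-d}H(s)^{-n}$, which proves ER. Part (a) of the Main Technical Theorem is completed by the following lemma.

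\begin{lemma}\label{notcomp}
The kneading sequence is not $K$-compressible for
\[
K=4\log H(s)/\log s .
\]
\end{lemma}

Suppose that it is. Let $B$ be the bound in \eqref{parse}, and let $\mathcal N$ be the infinite set of the corresponding $N$. At each place $v$ with $|t|_v<1$, the sequence $D_n$ converges in the completion $\Bbbk_v$. At $v_0$ its limit is $0$. We first show that this cannot happen at all such places.

\begin{sublemma}\label{second}
There is a place $v_1$ with $|t|_{v_1}<1$ at which the limit of $D_n$ is not zero.
\end{sublemma}

\begin{proof}
Otherwise, at each of the finitely many places with $|t|_v<1$, formula \eqref{determinant} gives $x_n=\pm\sum_{j\ge n}\theta_jt^{j-n+1}$, which is bounded. At the other places $|s|_v\le1$. It follows that $H(x_a-x_{a'})\le CN^d$ for $a,a'\le N$. The orbit is infinite, so
\[
|x_a-x_{a'}|\ge C^{-1}N^{-d}\qquad(1\le a<a'\le N).
\]
For $N\in\mathcal N$, the words in \eqref{parse} which repeat an earlier word have total length at least $N/2$. So some word of length $L\ge N/(2B)$ occurs at two positions $a<a'\le N$. Then
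\[
s^L|x_a-x_{a'}|=|x_{a+L}-x_{a'+L}|\le2 .
\]
For large $N$ these two estimates are incompatible.
\end{proof}

We use the following theorem of Schmidt and Schlickewei \cite[Section 7.2]{BG06}.

\begin{subspace}
Let $S$ be a finite set of places of $\Bbbk$ containing the archimedean ones, let $n\ge2$ and let $\eta>0$. For each $v\in S$ let $L_{v,1},\dots,L_{v,n}$ be linearly independent linear forms on $\Bbbk^n$. Then the vectors $z$ with $S$-integer coordinates such that
\[
\prod_{v\in S}\prod_{i=1}^n|L_{v,i}(z)|_v<H(z)^{-\eta}
\]
lie in finitely many proper subspaces of $\Bbbk^n$.
\end{subspace}

\begin{proof}[Proof of Lemma \ref{notcomp}]
To avoid repeated passage to subsequences, fix a non-principal ultrafilter on $\mathcal N$. Limits, bounds and the words ``almost all $N$'' refer to this ultrafilter, and we identify sequences which agree for almost all $N$. Sequences of integers then form a totally ordered group, in which each element is constant or tends to $\pm\infty$. Sequences in $\Bbbk$ form a field $\Bbbk^*$ containing $\Bbbk$.

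\subsection*{Step 1}
\emph{The kneading sum as a linear form.}
For a word $W=w_1\cdots w_L$ let $y(W)=\sum_{i=1}^Lw_1\cdots w_i\,t^i$. With $n_a=|W_1\cdots W_{a-1}|$, the decomposition \eqref{parse} gives
\begin{equation}\label{sum}
X:=D_{N+1}=1+\sum_{a=1}^b\theta_{n_a}t^{n_a}y(W_a).
\end{equation}
For almost all $N$, the number $b$, the signs $\theta_{n_a}$ and the pattern of equalities among the $W_a$ are the same. Let $\mathcal Y\subset\Bbbk^*$ consist of $1$ and the values $y(W)$ of the distinct words. By \eqref{height},
\begin{equation}\label{cost}
\prod_{y\in\mathcal Y}H(y)\le N^{dB}H(s)^{N/K}=N^{dB}s^{N/4}.
\end{equation}
Also $|X|\le s^{-N}$. At the place $v_1$, the number $|X|_{v_1}$ has a positive limit, and $|y|_{v_1}$ is bounded for each $y\in\mathcal Y$.

Let $\Gamma_0$ be the group generated by the integer sequences $1,n_1,\dots,n_b$. The quotient of $\Gamma_0$ by the constants is finitely generated and torsion free. Hence $\Gamma_0=\mathbb Z\oplus\Gamma$ with $\Gamma\cong\mathbb Z^g$. Every non-zero $\gamma\in\Gamma$ tends to $\pm\infty$ and is $O(N)$. We have $g\ge1$ because $n_b\ge N/2$.

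Let $\mathcal R\subset\Bbbk^*$ be the ring spanned over $\Bbbk$ by the $t^\gamma$, $\gamma\in\Gamma$. Consider a finite sum $F=\sum a_\gamma t^\gamma$ with coefficients in $\Bbbk$, not all zero, and let $o(F)$ be the least $\gamma$ with $a_\gamma\ne0$. Differences of distinct exponents tend to $\pm\infty$, so
\begin{equation}\label{dominant}
|F|_v\big/|t|_v^{o(F)}\longrightarrow|a_{o(F)}|_v\ne0\qquad\text{for }v=v_0\text{ and }v=v_1 .
\end{equation}
In particular the $t^\gamma$ are linearly independent over $\Bbbk$.

\subsection*{Step 2}
\emph{Removing the relations.}
Let $y_1,\dots,y_e$ be a maximal subfamily of $\mathcal Y$ which is linearly independent over $\mathcal R$. By \eqref{sum} there are $G,F_1,\dots,F_e\in\mathcal R$, with $G\ne0$, such that
\[
Y:=GX=F_1y_1+\dots+F_ey_e .
\]
Since $X\ne0$, some $F_i$ is non-zero. After relabelling and dividing by a monomial $t^\gamma$, we may assume that $o(F_1)=0$ and that $o(F_i)\ge0$ for all non-zero $F_i$.

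Now $|Y|_{v_1}$ is bounded. As $|X|_{v_1}$ has a positive limit, $|G|_{v_1}$ is bounded too. By \eqref{dominant} at $v_1$ we get $o(G)\ge0$. By \eqref{dominant} at $v_0$ we then find that $|G|$ is bounded. Therefore
\begin{equation}\label{gain}
|Y|\le Cs^{-N}.
\end{equation}

\subsection*{Step 3}
\emph{Many small forms.}
Let $E\subset\Gamma$ be the finite set of exponents which occur in the $F_i$. It contains $0$. Choose a box $\Lambda\subset\Gamma\cong\mathbb Z^g$ so large that $|\Lambda|\ge2$ and that $\Lambda'=\Lambda+E$ satisfies $|\Lambda'|\le2|\Lambda|$. Let $S$ consist of the archimedean places and those with $|t|_v\ne1$. Consider the vector $z$ with coordinates
\[
z_{i,\gamma}=t^\gamma y_i,\qquad 1\le i\le e,\quad\gamma\in\Lambda' .
\]
These are $S$-integers, and $H(z)\le\exp(CN)$. As elements of $\Bbbk^*$ they are linearly independent over $\Bbbk$, by the choice of the $y_i$ and the independence of the $t^\gamma$.

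For $\gamma\in\Lambda$ we have $t^\gamma Y=L_\gamma(z)$, where the linear form $L_\gamma$ has coefficients in $\Bbbk$ which do not depend on $N$. Since $o(F_1)=0$, this form involves $z_{1,\gamma}$ and involves no $z_{1,\gamma'}$ with $\gamma'<\gamma$.

At each $v\in S$ take the coordinate forms, except that at $v_0$ we replace $z_{1,\gamma}$ by $L_\gamma$ for every $\gamma\in\Lambda$. The resulting system is triangular, hence independent. Let $\Pi$ be the double product in the Subspace Theorem. We have $\prod_{v\in S}|t^\gamma|_v=1$. So an unchanged index $(i,\gamma)$ contributes at most $H(y_i)$ to $\Pi$, and a changed index contributes at most $|Y|H(y_1)$. By \eqref{cost} and \eqref{gain},
\[
\Pi\le|Y|^{|\Lambda|}\Big(\prod_{i=1}^eH(y_i)\Big)^{2|\Lambda|}
\le\big(CN^{2dB}s^{-N/2}\big)^{|\Lambda|}<s^{-N/3}
\]
for almost all $N$. Thus $\Pi<H(z)^{-\eta}$ for some fixed $\eta>0$.

By the Subspace Theorem, one proper subspace contains $z$ for almost all $N$. This is a non-trivial linear relation over $\Bbbk$ between the $z_{i,\gamma}\in\Bbbk^*$, and we have a contradiction.
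\end{proof}

\section{ER + NC implies decay of the scaling factors}\label{geometry}

From now on $s$ need not be algebraic. In this section $s$ satisfies ER and the critical point of $f$ is recurrent. We first show that the geometry of the principal nest cannot degenerate. We then show that if the scaling factors do not tend to zero, the kneading sequence is compressible.

\subsection{Bounds at every level}

Since $c_{r_m}\in I_m$, condition ER gives $\delta_m<Ar_m$. With \eqref{depth} and $q=1+1/(2A)$, we obtain
\begin{equation}\label{growth}
\delta_m<Ar_m,\qquad\delta_{m+1}\ge\delta_m+r_m/2\ge q\delta_m .
\end{equation}
If $r_m=r_{m+k}$, then $kr_m/2\le\delta_{m+k}<Ar_m$. Hence
\begin{equation}\label{cascade}
r_{m+k}>r_m\quad\text{whenever }k\ge2A .
\end{equation}

\begin{lemma}\label{bounds}
There is $R>0$ such that the following hold for all large $m$.
\begin{enumerate}
\item[(i)] $\lambda(W,I_m)\le R$ for every return domain $W$ of $I_m$.
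\item[(ii)] $\lambda(L_y(I_{m+1}),L_y(I_m))\le R$ for every $y$ whose orbit meets $I_{m+1}$.
\end{enumerate}
\end{lemma}

We need one estimate for passing through the critical point.

\begin{sublemma}\label{fold}
There is an increasing homeomorphism $\Phi$ of $[0,\infty)$, with $\Phi(x)\ge x$, such that
\[
\lambda(J,V)\le\Phi\big(\lambda(f^j(J),I_m)\big)
\]
whenever $V$ is a child of some $I_m$ of order $j$ and $J\subset V$ is an interval.
\end{sublemma}

\begin{proof}
Let $x=\lambda(f^j(J),I_m)$, which we may assume finite, and put $\xi=1/(e^x-1)$. Let $\hat V\supset f(V)$ be the interval mapped diffeomorphically onto $I_m$ by $f^{j-1}$. Let $a$ be its left endpoint and let $y=\inf f(J)$. By \eqref{schwarz} we have $\lambda(f(J),\hat V)\le x$, and so $y-a\ge\xi|f(J)|$.

Let $V'=f^{-1}([y,c_1])$ and $w=|V'|$. The interval $V'$ contains $J$ and shares an endpoint with it, and $c$ is in the middle third of $V'$. Hence $|f(J)|\ge C^{-1}|J|w^{\ell-1}$. Let $u$ be the length of either component of $V\setminus V'$. This component is mapped onto $(a,y)$, so $y-a\le Cu(w+u)^{\ell-1}$. Therefore
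\[
u(w+u)^{\ell-1}\ge C^{-1}\xi|J|w^{\ell-1}.
\]
Considering the cases $u\le w$ and $u>w$, and using $w\ge|J|$, we get $u\ge C^{-1}\min\{\xi,\xi^{1/\ell}\}|J|$. So, with $C\ge1$, we can take
\[
\Phi(x)=2\log\big(1+C\max\{e^x-1,(e^x-1)^{1/\ell}\}\big).\qedhere
\]
\end{proof}

We also use the following theorem of Martens \cite{Mar94}; see also \cite[Theorem A]{SV04} and \cite{LS12}. The condition $r_{m+1}>r_m$ says that the return to $I_m$ is non-central.

\begin{realbounds}
There is $R_0$ such that, if $I_0$ is small enough and $r_{m+1}>r_m$, then $\min\{\lambda_m,\lambda_{m+1}\}\le R_0$.
\end{realbounds}

\begin{proof}[Proof of Lemma \ref{bounds}]
Let $y$ first enter $I_{m+1}$ at time $n\ge0$, and let $V\ni y$ be the pull-back of $I_m$ of order $n$. By \eqref{central}, none of the pull-backs of $I_m$ along $y,\dots,f^{n-1}(y)$ contains $c$. So $f^n:V\to I_m$ is a diffeomorphism, and it takes $L_y(I_{m+1})$ onto $I_{m+1}$. By \eqref{nested} we have $V\subset L_y(I_m)$. Hence \eqref{schwarz} gives
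\begin{equation}\label{entry}
\lambda(L_y(I_{m+1}),L_y(I_m))\le\lambda_m .
\end{equation}

If $W$ is a return domain of $I_{m+1}$, then $f^{r_m}(W)\subset L_y(I_{m+1})$ for some $y\in I_m$. Since $L_y(I_m)=I_m$, inequality \eqref{entry} and Sublemma \ref{fold} give $\lambda(W,I_{m+1})\le\Phi(\lambda_m)$. In particular
\begin{equation}\label{next}
\lambda_{m+1}\le\Phi(\lambda_m).
\end{equation}
By \eqref{cascade} and the Real Bounds, the levels $m$ with $\lambda_m\le R_0$ occur with bounded gaps. By \eqref{next}, the sequence $\lambda_m$ is eventually bounded. Both statements follow.
\end{proof}

We put $\tau=\tanh(R/4)<1$.

\subsection{Bounded geometry forces compression}

\begin{lemma}\label{compress}
If $\sigma_m$ does not tend to zero, then the kneading sequence is $K$-compressible for every $K$.
\end{lemma}

Let $\mathcal M$ be an infinite set of levels on which $\sigma_m$ is bounded away from zero. By \eqref{compare} and \eqref{next}, for each fixed $k$ the factors $\sigma_{m-k}$ are also bounded away from zero for large $m\in\mathcal M$. So there are constants $\eta_k>0$ such that
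\begin{equation}\label{lower}
\lambda(I_{m+1},I_{m-k})\ge4\sigma_{m-k}\cdots\sigma_m\ge\eta_k
\qquad\text{for all large }m\in\mathcal M .
\end{equation}
We call $n\ge0$ a \emph{visit} to $I_i$ if $c_n\in I_i$. The next two sublemmas say that, up to time $r_m$, there are few visits to $I_{m-k}$, and that the late ones produce no children.

\begin{sublemma}\label{visits}
For each $k\ge0$ there is $B_k$ such that, for all large $m\in\mathcal M$, there are at most $B_k$ visits to $I_{m-k}$ in $[0,r_m)$.
\end{sublemma}

\begin{proof}
We can take $B_0=1$. Let $k\ge1$ and suppose that $B_{k-1}$ exists. Put $i=m-k$, and let $0=p_0<p_1<\dots<p_b=r_m$ be the visits to $I_i$ up to time $r_m$. Put
\[
J_a=f^{p_a}(I_{m+1}),\qquad u_a=\lambda(J_a,I_i).
\]
For $a<b$, the interval $J_a$ lies in a pull-back of $I_i$ of order $r_m-p_a$. By \eqref{nested} it lies in the return domain of $I_i$ containing $c_{p_a}$. So $u_a\le R$.

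Call $a<b$ central if $c_{p_a}\in I_{i+1}$. There are at most $B_{k-1}$ central indices, and $0$ is one of them. If $a$ is central, Sublemma \ref{fold} gives $u_a\le\Phi(u_{a+1})$. If it is not, \eqref{contract} and \eqref{schwarz} give $u_a\le\tau u_{a+1}$.

Suppose that there are $M$ consecutive non-central indices, starting at $a$. Then $u_a\le\tau^{M-1}R$. Going back from $a$ to $0$, we find
\[
\eta_k\le u_0\le\Phi^{B_{k-1}}(\tau^{M-1}R),
\]
where the exponent of $\Phi$ denotes iteration. This bounds $M$ independently of $m$, and hence bounds $b$.
\end{proof}

\begin{sublemma}\label{children}
For each $k_0\ge0$ there is $k\ge1$ such that, for all large $m\in\mathcal M$, the interval $I_{m-k}$ has no child of order $j\in[\delta_{m-k_0},r_m]$.
\end{sublemma}

\begin{proof}
Choose $k$ with $\Phi(\tau^{k-1}R)<\eta_{k_0}$, and suppose that $V$ is such a child. By \eqref{depth} we have $\delta(V)\ge j\ge\delta_{m-k_0}$. So $V\subset I_{m-k_0}$.

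The point $y=c_j\in I_{m-k}$ first enters $I_m$ at time $r_m-j$. Therefore
\[
f^j(I_{m+1})\subset L_y(I_m)\subset L_y(I_{m-1})\subset\dots\subset L_y(I_{m-k})=I_{m-k},
\]
and in particular $I_{m+1}\subset V$. By Lemma \ref{bounds}(ii) and \eqref{contract},
\[
\lambda(L_y(I_m),I_{m-k})\le\tau^{k-1}R .
\]
Sublemma \ref{fold} now gives
\[
\lambda(I_{m+1},I_{m-k_0})\le\lambda(I_{m+1},V)\le\Phi(\tau^{k-1}R)<\eta_{k_0},
\]
contrary to \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{compress}]
Given $K$, choose $k_0$ with $q^{k_0}\ge2AK$, and let $k$ be given by Sublemma \ref{children}. Take a large $m\in\mathcal M$ and put $\Delta=\delta_{m-k_0}$. We may assume $\Delta\ge2$. By \eqref{growth},
\begin{equation}\label{window}
r_m>\delta_m/A\ge2K\Delta .
\end{equation}
Let $i=m-k$, and let $0=p_0<\dots<p_b=r_m$ be the visits to $I_i$ up to time $r_m$. Then $b\le B_k$. Let $Z_a=\varepsilon_{p_a+1}\cdots\varepsilon_{p_{a+1}-1}$ be the word, possibly empty, between two consecutive visits.

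We claim that if $p_{a+1}\ge\Delta$, then $Z_a=Z_{a'}$ for some $a'<a$. Put $j=p_{a+1}$. For $0\le n\le j$, let $U_n\ni c_n$ be the pull-back of $I_i$ of order $j-n$. By Sublemma \ref{children}, $U_0$ is not a child. So $c\in U_p$ for some $1\le p<j$. Then $U_p\subset I_i$, so $p$ is a visit and $p\le p_a$. Since $U_p$ contains both $c$ and $c_p$, we have
\[
c_{n-p},\ c_n\in U_n\qquad(p\le n\le j).
\]
The intervals $U_{p_a}$ and $U_j$ lie in $I_i$, so $p_a-p$ and $j-p$ are visits. For $p_a<n<j$ the interval $U_n$ is disjoint from $I_i$, because $c_n\notin I_i$. For these $n$, therefore, $n-p$ is not a visit and $\varepsilon_{n-p}=\varepsilon_n$. Thus $p_a-p$ and $j-p$ are consecutive visits, and the word between them is $Z_a$. This proves the claim.

By induction, every $Z_a$ equals some $Z_{a'}$ with $p_{a'+1}<\Delta$. The decomposition
\[
\varepsilon_1\cdots\varepsilon_{r_m}=Z_0\,\varepsilon_{p_1}\,Z_1\,\varepsilon_{p_2}\cdots Z_{b-1}\,\varepsilon_{p_b}
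\]
has at most $2B_k$ words. The distinct ones have total length at most $\Delta+2$, which is at most $r_m/K$ by \eqref{window}. Since $B_k$ does not depend on $m$ and $r_m\to\infty$, the sequence is $K$-compressible.
\end{proof}

\begin{corollary}\label{decay}
If $s$ satisfies ER and NC and $c$ is recurrent, then $\sigma_m\to0$.
\end{corollary}

\section{Decay of the scaling factors implies LD}\label{derivative}

\subsection{Growth of the derivative}

\begin{lemma}\label{LD}
If $c$ is recurrent and $\sigma_m\to0$, then $f$ satisfies LD.
\end{lemma}

Let $I_m^*$ be the middle half of $I_m$. Choose $m_0$ such that $\sigma_m\le1/12$ for $m\ge m_0$. Then $I_{m+1}\subset I_m^*$ for $m\ge m_0$.

For $j\ge1$ with $c_j\in I_{m_0}^*$, let $m(j)$ be the largest $m$ with $c_j\in I_m^*$. Let $j^-$ be the last visit to $I_{m(j)+1}$ in $[0,j)$. It exists because $0$ is a visit, and $c_{j^-}\in I_{m_0}^*$.

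\begin{sublemma}\label{link}
There is $\kappa>0$, independent of $j$ and $m_0$, such that
\[
\prod_{j^-<n\le j}|Df(c_n)|\ge\kappa/\sigma_{m(j)} .
\]
\end{sublemma}

\begin{proof}
Write $m=m(j)$ and $p=j^-$. For $p\le n\le j$, let $U_n\ni c_n$ be the pull-back of $I_m$ of order $j-n$. By \eqref{central} we have $U_p\subset I_{m+1}$, and $c\notin U_n$ for $p<n<j$. Thus $g=f^{j-p-1}$ maps $U_{p+1}$ diffeomorphically onto $I_m$.

Let $a$ be the left endpoint of $U_{p+1}$. Then $(a,c_{p+1}]\subset f(U_p)\subset f(I_{m+1})$, so $|c_{p+1}-a|\le C|I_{m+1}|^\ell$. Since $c_j\in I_m^*$, inequality \eqref{schwarz} gives
\[
|Dg(c_{p+1})|\ge C^{-1}|I_m|/|I_{m+1}|^{\ell}.
\]
Since $c_j\notin I_{m+1}^*$, we have $|c_j-c|\ge|I_{m+1}|/12$. So $|Df(c_j)|\ge C^{-1}|I_{m+1}|^{\ell-1}$. The product of these two estimates is the statement.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LD}]
Increase $m_0$ so that $\kappa/\sigma_m\ge1$ for $m\ge m_0$. Let $M>m_0$ and $n\ge r_M$. Let $j_0$ be the last time in $[1,n]$ with $c_{j_0}\in I_{m_0}^*$, so that $j_0\ge r_M$. By Ma\~n\'e's theorem,
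\[
\prod_{j_0<i\le n}|Df(c_i)|\ge\kappa'
\]
for a constant $\kappa'>0$ which depends only on $f$ and $m_0$.

Define $j_{a+1}=j_a^-$ until we reach $0$. The intervals of time $(j_{a+1},j_a]$ partition $(0,j_0]$. By Sublemma \ref{link}, each of them contributes a factor at least $1$ to $|Df^n(c_1)|$.

One of these intervals contains $r_M$. If $r_M=j_a$, then $c_{j_a}\in I_M\subset I_{M-1}^*$, so $m(j_a)\ge M-1$. If $j_{a+1}<r_M<j_a$, then $c_{r_M}\notin I_{m(j_a)+1}$, so $m(j_a)\ge M$. In both cases
\[
|Df^n(c_1)|\ge\kappa\kappa'\inf_{m\ge M-1}\sigma_m^{-1}\qquad\text{for all }n\ge r_M .
\]
The right-hand side tends to infinity with $M$.
\end{proof}

\subsection{Proofs of the theorems}

Part (a) of the Main Technical Theorem was proved in section \ref{arith}. For part (b), note that ER makes $0$ non-periodic, so Lemma \ref{conj} applies. If $c$ is not recurrent, LD follows from Ma\~n\'e's theorem. If $c$ is recurrent, LD follows from Corollary \ref{decay} and Lemma \ref{LD}.

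Finally, let $f$ be as in the Main Theorem. If the orbit of $0$ under $T_s$ is finite, then $c$ is not recurrent by Lemma \ref{conj}, and Ma\~n\'e's theorem again gives LD. If the orbit is infinite, we apply (a) and then (b). \qed

\end{document}
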